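\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry,hyperref}

\DeclareMathOperator*{\colim}{colim}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Mfld}{\mathrm{Mfld}}
\newcommand{\SepStk}{\mathrm{SepStk}}
\newcommand{\Eucl}{\mathrm{Eucl}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Glo}{\mathrm{Glo}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\Piinfty}{\Pi_\infty}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\quot}{/\!\!/}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
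\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\title{Orbit spaces and the cobordism category of stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the homotopy type of the cobordism category of separated differentiable stacks, in terms of Spanier--Whitehead duals of orbit spaces of representation spheres. This gives the homotopy type of the equivariant cobordism category for every compact Lie group, previously known for finite groups by work of Galatius--Sz\H{u}cs, as well as that of the cobordism category of orbifolds.
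\end{abstract}

\tableofcontents

\section{Introduction}
Closed $(m-1)$-manifolds and the cobordisms between them form a category whose classifying space carries much geometric information. Its components are the bordism classes, its loop space supplies characteristic classes of manifold bundles, and it governs invertible field theories. Galatius, Madsen, Tillmann and Weiss \cite{GMTW09} identified this space with $\Omega^{\infty-1}MTO(m)$, refining the Pontryagin--Thom theorem.

In this article we solve the corresponding problem for manifolds with an action of an arbitrary compact Lie group $G$. We treat it as a case of the same problem for \emph{separated differentiable stacks}, which include the quotients $M\quot G$ as well as all orbifolds.

Earlier results cover the following cases:
\begin{itemize}
\item For finite $G$, Galatius and Sz\H{u}cs \cite{GS21} identified the classifying space of the equivariant cobordism category with the fixed points $(\Omega^{\infty-1}MTO_m)^G$ of a genuine Thom $G$-spectrum.
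\item If $G$ is a product of a finite group and a torus, Wasserman \cite{Was69} identified the geometric bordism groups $\mathcal N_*^G$ with the homotopy groups of a Thom $G$-spectrum. See \cite[\S6.2]{Sch18}, where it is also shown that this fails for $G=SU(2)$.
\item Pardon \cite{Par23} proved a Pontryagin--Thom theorem for the bordism groups of orbifolds. It rests on the existence of enough vector bundles, which can fail once the isotropy groups have positive dimension \cite[\S5]{LO01}.
\end{itemize}
To our knowledge, the homotopy type of the equivariant cobordism category was not known for any group of positive dimension. The formula of Galatius--Sz\H{u}cs does not extend. For the circle group $\bbT$ and $m=0$ all actions are trivial, so the classifying space is $\Omega^{\infty-1}\bbS$, whereas the fixed points of the $\bbT$-sphere spectrum have a further summand $\Sigma\Sigma^\infty_+B\bbT$ for every finite subgroup. The source of the difficulty is that an invariant submanifold of a representation must contain the orbit of each of its points.

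We therefore use no ambient representation. Instead we take up the idea behind the work of Clough, Cnossen and Linskens \cite{CCL24}. They equip stacks with the topology of open coverings, which is the topology of the coarse space. The \emph{Euclidean stacks} $V\quot H$, with $V$ a representation of a compact Lie group $H$, form a basis for it, and homotopy invariant data are determined at their origins. We apply this to open embeddings, and carry out the Pontryagin--Thom construction on the coarse space.

Fix a dimension $d$ and a structure $\theta$ on $d$-dimensional stacks. We assume that $\theta$ is \emph{flexible} (Definition~\ref{def:flexible}), a condition satisfied by tangential structures and by maps to a background stack. Let $\Eucl_d^\theta$ be the $\infty$-category of Euclidean stacks with $\theta$-structure and spaces of open embeddings. An open embedding induces a collapse map between the one-point compactifications $S^V/H$ of the coarse spaces, so their Spanier--Whitehead duals $\bbD(S^V/H)$ form a covariant functor.

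\begin{theorem*}[\ref{thm:main}]
The classifying space of the cobordism category of $d$-dimensional separated stacks with $\theta$-structure is given by
\[
B\Cob_d^\theta\simeq\Omega^{\infty-1}\MT\theta,\qquad\text{where}\qquad
\MT\theta:=\colim_{V\quot H\,\in\,\Eucl_d^\theta}\bbD(S^V/H).
\]
\end{theorem*}

For manifolds the indexing category is $BO(d)$ and the colimit is $MTO(d)$. For a compact Lie group $G$, let $\Disk_m^G$ be the $\infty$-category of $m$-dimensional $G$-manifolds of the form $G\times_HV$ and equivariant open embeddings.

\begin{corollary*}[\ref{cor:G} and \ref{cor:layers}]
For every compact Lie group $G$, the cobordism category of $m$-dimensional $G$-manifolds has classifying space $\Omega^{\infty-1}\MT_m^G$, where
\[
\MT_m^G=\colim_{G\times_HV\,\in\,\Disk_m^G}\bbD(S^V/H).
\]
In particular $\mathcal N^G_{m-1}\cong\pi_{-1}\MT_m^G$. This spectrum has a filtration with one layer $MTO(\dim V^H)\wedge BW_+$ for each isomorphism class of $G\times_HV$, where $W$ is the Weyl group of $H$ in $G\times O(V/V^H)$.
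\end{corollary*}

The result also holds with tangential structures, and for proper actions of non-compact Lie groups.

Several ingredients of the proof are adapted from the case of manifolds. The use of sheaves and regular values goes back to \cite{MW07,GMTW09}, and delooping one coordinate at a time to \cite{GRW10}. Cobordism categories of germs with sheaves of structures appear in \cite{Aya08,ST11,GP20}. Attaching the trace of a family to the boundary of a cobordism is the mechanism behind the fiber sequences of \cite{Gen12,Ste21}. Categories of local models and embeddings are central in \cite{AFT17}. Spectra glued from one Thom spectrum for each singularity type occur in \cite{RS98,Per15}, and our filtration lifts the isotropy separation of Conner and Floyd \cite{CF64}. A category of conically smooth stratified bordisms was recently constructed in \cite{FdA26}.

\subsection*{Structure of the article}
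Subsections~\ref{sub:stacks} and \ref{sub:germs} introduce structures on stacks and the cobordism category, and identify its classifying space with the first space of a prespectrum. In Subsection~\ref{sub:deloop} we show that this is an $\Omega$-spectrum from that space on. In Subsection~\ref{sub:eucl} we identify it with $\MT\theta$, which proves the main theorem. Section~\ref{sec:cons} constructs the isotropy filtration and treats Lie group actions, orbifolds and global spaces.

\section{The cobordism category of stacks}
In this section we define $\Cob_d^\theta$ and compute its classifying space.

\subsection{Stacks and structures}\label{sub:stacks}

\begin{notation}
We write $\Shv(\Mfld)$ for the $\infty$-category of sheaves of spaces on smooth manifolds. Equivalences of sheaves are detected on the stalks at pointed manifolds $(S,s)$. The homotopy type functor $\Piinfty$ from sheaves to spaces preserves colimits and finite products, and sends $\R$ to a point; see \cite{ADH21}. A map inverted by $\Piinfty$ is called a \emph{weak equivalence}.
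\end{notation}

\begin{convention}
By a \emph{stack} we mean a separated differentiable stack as in \cite[\S2.1]{CCL24}, of pure dimension and with a second countable atlas. Thus $M\quot G$ has dimension $\dim M-\dim G$, which may be negative. The coarse space $|\Ww|$ of a stack $\Ww$ is locally compact Hausdorff, and its open subsets correspond to the open substacks. Submersions from a stack to a manifold are defined using an atlas, so Sard's theorem is available.
\end{convention}

\begin{proposition}\label{prop:local}
\begin{enumerate}[(1)]
\item The Euclidean open substacks of a stack $\Ww$ form a basis of $|\Ww|$. The $\infty$-topos $\Shv(|\Ww|)$ is hypercomplete, and $\Ww$ has smooth partitions of unity.
\item Let $p\colon\Ee\to S$ be a submersion from a stack to a manifold, and let $K\subseteq|\Ee_s|$ be a compact subset of a fiber. There are open neighborhoods $\Ww\subseteq\Ee_s$ of $K$ and $S'\subseteq S$ of $s$, and an open embedding $S'\times\Ww\to\Ee$ over $S$ which extends the inclusion of $\Ww$.
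\end{enumerate}
\end{proposition}
\begin{proof}
For (1), see \cite[Proposition~2.7 and the proof of Corollary~2.8]{CCL24}. Bump functions are given by radial functions in Euclidean charts.

For (2), we use that a proper Lie groupoid is linearizable around any saturated embedded submanifold \cite[\S5]{dHF18}. The normal bundle of $\Ee_s$ is trivialized by $dp$, so a neighborhood of $\Ee_s$ is isomorphic to a neighborhood of the zero section of $T_sS\times\Ee_s$. In these coordinates $v\mapsto p(v,w)$ is a local diffeomorphism at $0$ for each $w$. Since $K$ is compact, the inverse function theorem with parameters gives the embedding.
\end{proof}

The \emph{type} of a point of $|\Ww|$ is the isomorphism class of a Euclidean neighborhood centered at it, equivalently of its isotropy group together with the slice representation. A set of types is \emph{open} if, whenever it contains $V\quot H$, it contains the types of all points of $V\quot H$.

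\begin{definition}[Structure]
A \emph{family} $\Ee/S$ is a submersion $p\colon\Ee\to S$ from a stack to a manifold with $d$-dimensional fibers. A morphism $\Ee'/S'\to\Ee/S$ is a commutative square for which $\Ee'\to\Ee\times_SS'$ is an open embedding. A \emph{structure} is a presheaf of spaces $\theta$ on families which satisfies descent for coverings of $\Ee$ by open subfamilies $\Ee_i/S_i$. In particular $\theta(\emptyset/S)$ is contractible.
\end{definition}

Let $\Ee/S$ be a family and let $h\colon\Ee\to\R$ be such that $(p,h)\colon\Ee\to S\times\R$ is a submersion. For a smooth map $g\colon T\times\R\to S$, let $\Ee^g$ be the pullback of $(p,h)$ along $(t,y)\mapsto(g(t,y),y)$. This is a family over $T$: its fiber over $t$ consists, at height $y$, of the slice $h=y$ of $\Ee_{g(t,y)}$. Let $O_g\subseteq T\times\R$ be the union of the open boxes on which $g$ is independent of $y$. Over each such box, $\Ee^g\to\Ee$ is a morphism of families. Hence any $\ell\in\theta(\Ee/S)$ induces a structure on the part of $\Ee^g$ over $O_g$.

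\begin{definition}[Flexibility]\label{def:flexible}
The structure $\theta$ is \emph{flexible} if, for all such $\Ee$, $h$, $g$ and $\ell$, the induced structure extends to $\Ee^g/T$.
\end{definition}

\begin{proposition}\label{prop:examples}
The following structures are flexible.
\begin{enumerate}[(1)]
\item The structure $\theta_\Xx(\Ee/S)=\Xx(\Ee)$, for a sheaf $\Xx\in\Shv(\SepStk)$ on the site of \cite{CCL24}.
\item The restriction $\theta_\Ff$ of a flexible structure $\theta$ to families whose fibers only have types in an open set $\Ff$.
\item For a Lie group $G$ and a $(G\times GL_m)$-space $\Theta$, where $m=d+\dim G$: a presentation $\Ee=E\quot G$ with $E$ a proper $G$-manifold, together with an equivariant continuous map from the vertical frame bundle of $E\to S$ to $\Theta$.
\item For a $GL_d$-space $\Theta$: the condition that $\Ee$ be an orbifold, together with an equivariant continuous map from its vertical frame bundle to $\Theta$.
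\end{enumerate}
\end{proposition}
\begin{proof}
In (1) we pull back along $\Ee^g\to\Ee$. For (2), note that the fibers of both $\Ee/S$ and $\Ee^g/T$ are locally products of $\R$ with a fiber of $(p,h)$, so no new types occur.

In (3), the pullback $E^g$ is again a proper $G$-manifold. Choose an invariant metric on $E$ and let $L$ be the orthogonal complement of $\ker d(p,h)$ in $\ker dh$, so that $TE=\ker dp\oplus L$. The differential of $E^g\to E$, followed by the projection along $L$, is an equivariant map of vertical tangent bundles. It is the identity on $\ker d(p,h)$ and commutes with $dh$, so it is a fiberwise isomorphism. Over $O_g$ it equals the differential. Composing with $\ell$ gives the extension. The proof of (4) is the same.
\end{proof}

From now on we fix a flexible structure $\theta$.

\subsection{Germs and cobordisms}\label{sub:germs}

\begin{construction}
For an open subset $O\subseteq S\times\R^n$, let $\Psi(O)$ be the space of triples $(\Ee/S,\ell,f)$, where $\ell\in\theta(\Ee/S)$ and $f\colon\Ee\to\R^n$ is a smooth map such that $(p,f)$ is a proper map $|\Ee|\to O$. Separatedness and properness are local over $O$, so this is a sheaf on $S\times\R^n$. Triples can also be pulled back along maps $S'\to S$.

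If $A\subseteq S\times\R^n$ is closed and proper over $S$, a \emph{germ along $A$} is a point of $\colim_{O\supseteq A}\Psi(O)$. When we speak of a sheaf of germs, we sheafify in $S$; this does not change stalks. Germs can be glued: on stalks, a germ along $A\cup B$ is the same as a pair of germs along $A$ and $B$ with an identification along $A\cap B$ \cite[Theorem~7.3.4.9]{Lur09}.

We let $\Psi_n\in\Shv(\Mfld)$ be the sheaf of germs along $S\times\{0\}$, pointed by the empty germ.
\end{construction}

\begin{remark}\label{rem:stalk}
The stalk of $\Psi_n$ at $(S,s)$ is also the space of triples for which the zero set $K=\{p=s,\ f=0\}$ is compact, where we only remember arbitrarily small neighborhoods of $K$. Indeed, a relatively compact neighborhood of $K$ is proper over the complement of the image of its frontier. Conversely, if $(p,f)$ is proper, the preimages of neighborhoods of $(s,0)$ form a neighborhood basis of $K$.
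\end{remark}

Now fix $n\geq0$ and write maps to $\R^{n+1}=\R^n\times\R$ as $(f,h)$. For smooth functions $a\leq b$ on $S$, a germ \emph{along $[a,b]$} is a germ along $\{(s,0,y)\mid a(s)\leq y\leq b(s)\}$. A \emph{wall} of such a germ is a smooth function $c\colon S\to(0,1)$ with $a\leq c\leq b$ such that $h$ is a submersion on the fibers of $p$ at every point where $f=0$ and $h=c\circ p$. We use the following sheaves:
\begin{itemize}
\item $D$ is the sheaf of germs along $[0,1]$, and $P$ is the sheaf of germs along $[-2,1]$ which are empty at $-2$.
\item $\tilde N_q$ and $\tilde P_q$ consist of a section of $D$, respectively $P$, together with walls $a_0\leq\dots\leq a_q$.
\item $N_q$ consists of germs along $[a_0,a_q]$ with walls $a_0\leq\dots\leq a_q$. Similarly, $P_q$ consists of germs along $[-2,a_q]$ which are empty at $-2$, with walls $a_0\leq\dots\leq a_q$.
\end{itemize}
Forgetting and repeating walls makes the last four into simplicial sheaves. Restriction gives compatible maps $P\to D$, $\tilde P_\bullet\to\tilde N_\bullet$ and $P_\bullet\to N_\bullet$. By gluing, $N_\bullet$ is the nerve of a category object in $\Shv(\Mfld)$.

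\begin{definition}[Cobordism category]
The \emph{cobordism category} $\Cob_d^\theta$ is the category object $N_\bullet$ for $n=0$. Its objects are closed $(d-1)$-dimensional stacks with a germ of a collar, and its morphisms are compact cobordisms, all carrying $\theta$-structures. Its \emph{classifying space} is $B\Cob_d^\theta:=\Piinfty|N_\bullet|$.
\end{definition}

\begin{proposition}\label{prop:walls}
Let $n\geq0$.
\begin{enumerate}[(1)]
\item The maps $|\tilde N_\bullet|\to D$ and $|\tilde P_\bullet|\to P$ are equivalences of sheaves.
\item The restrictions $\tilde N_q\to N_q$ and $\tilde P_q\to P_q$ are weak equivalences. So is the map $D\to\Psi_{n+1}$ which takes the germ at $h=1/2$.
\item The space $\Piinfty P$ is contractible.
\end{enumerate}
In particular, $B\Cob_d^\theta\simeq\Piinfty\Psi_1$.
\end{proposition}
\begin{proof}
For (1), the fiber over a point of the stalk at $(S,s)$ is the nerve of the poset of germs of walls. By properness, every regular value in $(0,1)$ of $h$ on $\Ee_s$ is a constant wall near $s$. By Sard's theorem such values exist arbitrarily close to $1$. So the poset is directed, and its nerve is contractible.

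For (2), let $0<\epsilon\leq1$ and put $J^\epsilon=[(1-\epsilon)a_0,\ a_q+\epsilon(1-a_q)]$. Let $N_q^\epsilon$ be the sheaf of germs along $J^\epsilon$ with walls $a_0\leq\dots\leq a_q$. Then $N_q^1=\tilde N_q$ and $\colim_{\epsilon\to0}N_q^\epsilon=N_q$. Choose diffeomorphisms $\varphi_\epsilon$ of $\R$, depending smoothly on $(\epsilon,a_0,a_q)$, which are the identity near $[a_0,a_q]$, carry $J^\epsilon$ onto $[0,1]$, and satisfy $\varphi_1=\mathrm{id}$. Replacing $h$ by $\varphi_\epsilon\circ h$ identifies $N_q^\epsilon$ with $N_q^1$. The composite $N_q^1\to N_q^\epsilon\cong N_q^1$ is smoothly homotopic to the identity, by varying $\epsilon$. Hence each $N_q^1\to N_q^\epsilon$ is a weak equivalence, and so is the map to the colimit. For $P_q$ we use only the right end of the interval. For $D$ we take $a_0=a_q=1/2$ and impose no regularity.

For (3), extend a germ by the empty stack below $-2$, and replace $h$ by $h+t$ for $0\leq t\leq4$. This contracts $P$ to the empty germ.
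\end{proof}

\begin{remark}
The same proof shows that the semi-simplicial sheaf defined by $a_0<\dots<a_q$ also has realization $\Piinfty\Psi_1$. For $G$-manifolds, Ehresmann's theorem identifies the homotopy type of its $q$-th term. It is the disjoint union, over chains of $q$ composable cobordisms, of the homotopy quotients of the spaces of structures by the equivariant diffeomorphism groups; height functions and collars are contractible choices. This is the homotopy type of the nerve of the embedded cobordism category of \cite{GMTW09,GS21}, so we are computing the usual classifying space.
\end{remark}

\subsection{Delooping}\label{sub:deloop}
Let $\mathsf S$ be the quotient sheaf $\R/(\R\smallsetminus0)$, so that $\Piinfty\mathsf S\simeq S^1$. The assignment $((\Ee,\ell,f),t)\mapsto(\Ee,\ell,(f,t))$ defines a map $\Psi_n\wedge\mathsf S\to\Psi_{n+1}$. These maps make the spaces $\Piinfty\Psi_n$ into a prespectrum. We will show that it is an $\Omega$-spectrum for $n\geq1$.

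Call a map of sheaves $X\to Y$ \emph{sharp} if $\Piinfty$ preserves the pullback square $X\times_YM$ for every map $M\to Y$.

\begin{lemma}\label{lem:sharp}
Let $X\to Y$ be a map of sheaves. Let $I$ be a class of maps $\R^k\to Y$, for varying $k$, which is closed under precomposition and contains every such map locally. Suppose that $X\times_Y\{0\}\to X\times_Y\R^k$ is a weak equivalence for every map in $I$. Then $X\to Y$ is sharp.
\end{lemma}
\begin{proof}
Regard $I$ as a full subcategory of the Euclidean spaces over $Y$. Then $Y=\colim_I\R^k$, and $X=\colim_IX\times_Y\R^k$ because colimits are universal. By translation the hypothesis holds at every point of $\R^k$. By two-out-of-three, the diagram $\Piinfty(X\times_Y\R^k)$ therefore sends all morphisms of $I$ to equivalences. It follows that the fiber of $\Piinfty X\to\Piinfty Y\simeq|I|$ over a point $y\colon\mathrm{pt}\to Y$ is $\Piinfty(X\times_Y\mathrm{pt})$. The hypothesis is inherited by the base change along any $M\to Y$, and the claim follows by comparing fibers.
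\end{proof}

The next lemma is the only place where flexibility is used.

\begin{lemma}\label{lem:collar}
The restriction $P_0\to N_0$ is sharp.
\end{lemma}
\begin{proof}
Choose a smooth family of diffeomorphisms of $\R$ which fix $(-\infty,0]$ and move $a_0$ to $a:=1/2$. This splits off the position of the wall as a factor $(0,1)$ of both sheaves, so we may assume that the wall is the constant $a$.

Let $I$ consist of the maps $x\colon S=\R^k\to N_0$ with the following property: for some $0<\epsilon<1/2$, the germ $x$ is represented by a triple $\bar x=(\Ee,\ell,(f,h))$ over a neighborhood of $S\times\{0\}\times[a-\epsilon,a]$ for which $(p,h)$ is a submersion. This class is closed under precomposition. It contains every map locally, by properness. Fix $x$ and $\bar x$.

For $0<\delta\leq\epsilon$, let $X^\delta$ be the sheaf whose sections over $T$ consist of a map $s\colon T\to S$, a section of $P_0$, and an identification of that section with $s^*\bar x$ along $[a-\delta,a]$. Let $F^\delta\subseteq X^\delta$ be the subsheaf where $s=0$. The map to be examined in Lemma~\ref{lem:sharp} is the colimit of the inclusions $F^\delta\to X^\delta$ as $\delta\to0$.

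Choose smooth functions $\mu\colon\R\to[0,1]$ and $\lambda\colon\R^2\to[0,1]$ such that
\[
\mu(1)=0,\qquad
\lambda(t,y)=1\ \text{ if }t\leq\tfrac13\text{ or }y\leq a-\tfrac23\delta,\qquad
\lambda(t,y)=\mu(t)\ \text{ if }y\geq a-\tfrac13\delta.
\]
Define $g\colon(S\times\R)\times\R\to S$ by $g(s,t,y)=\lambda(t,y)s$. The family $\Ee^g$ over $S\times\R$ inherits the map $(f,h)$, and by flexibility it carries a structure extending the induced one. It thus defines a germ along $[a-\delta,a]$. At the parameter $(s,t)$, this germ agrees with $\bar x$ at $s$ near the height $a-\delta$, and at all heights if $t<1/3$. Above the height $a-\delta/3$ it agrees with $\bar x$ at $\mu(t)s$.

Replacing the part of a section of $X^\delta$ over $[a-\delta,a]$ by this germ defines a map
\[
X^\delta\times\R\to X^{\delta/4}
\]
covering $(s,t)\mapsto\mu(t)s$. At $t=0$ it is the canonical map, and at $t=1$ it lands in $F^{\delta/4}$. For all $t$ it carries $F^\delta$ into $F^{\delta/4}$. After applying $\Piinfty$, the canonical map of pairs $(X^\delta,F^\delta)\to(X^{\delta/4},F^{\delta/4})$ is therefore homotopic to a map into $F^{\delta/4}$. Hence the colimit of the inclusions is a weak equivalence.
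\end{proof}

\begin{lemma}\label{lem:shear}
If $n\geq1$, the degeneracy map $\Piinfty N_0\to\Piinfty N_1$ is surjective on components.
\end{lemma}
\begin{proof}
Every component contains a point $(\Ee,\ell,(f,h),a_0\leq a_1)$ of $N_1(\mathrm{pt})$. We may assume that $(f,h)$ is proper over $B\times(a_0-\eta,a_1+\eta)$ for a ball $B$ around $0$, and that $a_0$ and $a_1$ are regular values of $h$. By Sard's theorem, some $z\in B$ is a regular value of $f$ and of its restrictions to $h^{-1}(a_0)$ and $h^{-1}(a_1)$. Using the path $f-tz$, we may assume that $z=0$.

Let $f_1$ be the first coordinate of $f$, and consider the compact set $K=\{f=0,\ a_0\leq h\leq a_1\}$. The form $df_1$ is nonzero on $K$, and it is independent of $dh$ at the points of $K$ on the two walls. The functions $h+tf_1$ all agree where $f=0$, so they define a path in $N_1$. For large $t$, the form $dh+t\,df_1$ vanishes nowhere on $K$. Every value between $a_0$ and $a_1$ is then a wall, and we may slide $a_1$ down to $a_0$.
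\end{proof}

\begin{proposition}\label{prop:omega}
For $n\geq1$, the structure map $\Piinfty\Psi_n\to\Omega\Piinfty\Psi_{n+1}$ is an equivalence.
\end{proposition}
\begin{proof}
We first show that $\Piinfty P_\bullet\to\Piinfty N_\bullet$ is a cartesian transformation. By gluing, $P_q\simeq P_0\times_{N_0}N_q$, where the pullback is formed using the initial vertex. By Lemma~\ref{lem:collar}, the naturality square is therefore cartesian for each map $[q']\to[q]$ which preserves $0$.

Consider next the final vertex $[0]\to[1]$. Whether its square induces an equivalence on the fibers over a point of $\Piinfty N_1$ depends only on the component of that point. It does so over degenerate points, because the square for the degeneracy is cartesian. By Lemma~\ref{lem:shear} it does so everywhere. Any vertex $[0]\to[q]$ factors as the final vertex of $[1]$ followed by a map preserving $0$. So the squares for all vertices are cartesian, and by cancellation so are all the others.

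By Proposition~\ref{prop:walls}(2), the transformation $\Piinfty\tilde P_\bullet\to\Piinfty\tilde N_\bullet$ is also cartesian. By Proposition~\ref{prop:walls}(1) and descent \cite[Theorem~6.1.3.9]{Lur09}, the map $\Piinfty\tilde P_0\to\Piinfty\tilde N_0$ is a base change of $\Piinfty P\to\Piinfty D$.

Define $j\colon\Psi_n\to\tilde P_0$ by setting $h=-1$ and $a_0=1/2$. It lies over the empty germ with wall $1/2$. The fiber of $P_0\to N_0$ over this point consists of a germ in $\Psi_n$ and a germ of a function $h$ taking values in $(-2,1/2)$ on the zero set of $f$. Such functions form a convex set, so $j$ induces a weak equivalence to this fiber. By Lemma~\ref{lem:collar}, we obtain a fiber sequence
\[
\Piinfty\Psi_n\to\Piinfty P\to\Piinfty D\simeq\Piinfty\Psi_{n+1}.
\]
The contraction of $P$ from Proposition~\ref{prop:walls}(3) now yields an equivalence $\Piinfty\Psi_n\to\Omega\Piinfty\Psi_{n+1}$. It sends $(\Ee,\ell,f)$ to the loop $t\mapsto(\Ee,\ell,(f,t-\frac32))$, for $0\leq t\leq4$, so it is the structure map.
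\end{proof}

\subsection{Reduction to Euclidean stacks}\label{sub:eucl}
It remains to identify the spectrum associated with the $\Piinfty\Psi_n$.

\begin{notation}
For $d$-dimensional stacks $\Ww$ and $\Ww'$, let $\Emb(\Ww,\Ww')$ be the sheaf of open embeddings $S\times\Ww\to S\times\Ww'$ over $S$. Let $\theta(\Ww)$ be the sheaf $S\mapsto\theta(S\times\Ww/S)$. Applying $\Piinfty$, we obtain an $\infty$-category $\Emb_d$ of $d$-dimensional stacks and a presheaf $\Piinfty\theta$ on it. We write $\Emb_d^\theta$ for the $\infty$-category of elements of this presheaf. We write $\Eucl_d\subseteq\Emb_d$ and $\Eucl_d^\theta\subseteq\Emb_d^\theta$ for the full subcategories of Euclidean stacks.
\end{notation}

For a second countable locally compact Hausdorff space $X$, let $C_n(X)$ be the sheaf of continuous maps $S\times X\to S^n=\R^n\cup\{\infty\}$ which equal $\infty$ outside a closed set proper over $S$. The spaces $\Piinfty C_n(X)$ form a prespectrum. The associated spectrum $\Gamma_c(X)$ represents the compactly supported stable cohomotopy of $X$. It is covariant for open embeddings, commutes with directed unions, and has cofiber sequences
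\begin{equation}\label{eq:loc}
\Gamma_c(O)\to\Gamma_c(X)\to\Gamma_c(X\smallsetminus O)
\end{equation}
for open $O\subseteq X$. In particular it is a cosheaf on $X$. Since $S^V/H$ is a finite complex, we have $\Gamma_c(V/H)\simeq\bbD(S^V/H)$. We may thus write
\[
\MT\theta=\colim_{\Uu\in\Eucl_d^\theta}\Gamma_c(|\Uu|).
\]

For a stack $\Ww$, let $Z_n(\Ww)$ be the sheaf of pairs $(Z,f)$, where $Z\subseteq S\times|\Ww|$ is closed and proper over $S$, and $f$ is a germ along $Z$ of a smooth map to $\R^n$ with zero set $Z$. These sheaves are covariant for families of open embeddings. They have structure maps $Z_n(\Ww)\wedge\mathsf S\to Z_{n+1}(\Ww)$, where $\mathsf S=Z_1(\mathrm{pt})$.

\begin{lemma}\label{lem:zero}
The spectrum associated with the spaces $\Piinfty Z_n(\Ww)$ is naturally equivalent to $\Gamma_c(|\Ww|)$.
\end{lemma}
\begin{proof}
Let $C_n'(\Ww)\subseteq C_n(|\Ww|)$ consist of the maps which are smooth near their zero set. The maps $C_n(|\Ww|)\leftarrow C_n'(\Ww)\to Z_n(\Ww)$ are natural and compatible with smash products, so it suffices to show that they are weak equivalences. By \cite[Proposition~2.18]{MW07}, we need only lift sections up to concordance, relative to a given lift near a closed subset of $S$.

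For the left map this is relative smooth approximation, using partitions of unity. For the right map, a germ $f$ extends to $f/\rho$, where $\rho$ is a cutoff function which equals $1$ near $Z$ and whose support is proper over $S$. Two extensions agree near $Z$, and elsewhere they take values in $S^n\smallsetminus\{0\}\cong\R^n$. They can therefore be interpolated linearly using a cutoff function on $S$.
\end{proof}

\begin{proposition}\label{prop:bar}
There is an equivalence of prespectra $\Piinfty\Psi_\bullet\simeq\colim_{\Ww\in\Emb_d^\theta}\Piinfty Z_\bullet(\Ww)$.
\end{proposition}
\begin{proof}
Consider the two-sided bar construction
\[
B_q=\coprod_{\Ww_0,\dots,\Ww_q}Z_n(\Ww_0)\times\Emb(\Ww_0,\Ww_1)\times\dots\times\Emb(\Ww_{q-1},\Ww_q)\times\theta(\Ww_q)
\]
in sheaves. Since $\Piinfty$ preserves colimits and finite products, $\Piinfty|B_\bullet|$ is the colimit of the spaces $\Piinfty Z_n(\Ww)$ over $\Emb_d^\theta$. This colimit may equally be formed in pointed spaces, as $\Emb_d^\theta$ has the initial object $\emptyset$. Taking the germ of $(S\times\Ww,\ell,f)$ along $Z$ defines a map $|B_\bullet|\to\Psi_n$, compatible with base points and structure maps. We show that it is an equivalence on the stalk at $(S,s)$.

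The stalk of $|B_\bullet|$ is the classifying space of an $\infty$-category $\mathcal T$. Its objects are triples $(\Ww,\ell,(Z,f))$ defined near $s$. Its morphisms are germs at $s$ of families of open embeddings respecting $\ell$ and $(Z,f)$. Let $\mathcal T_x$ be the fiber of $\mathcal T$ over a point $x$ of the stalk of $\Psi_n$. It is nonempty by Proposition~\ref{prop:local}(2).

Choose an object $\Ww$ of $\mathcal T_x$, and let $\mathcal O$ be the poset of open neighborhoods of the compact set $Z_s$ in $\Ww$. Restriction defines a functor $\mathcal O\to\mathcal T_x$. For any $\Ww'\in\mathcal T_x$, the filtered colimit
\[
\colim_{\Ww''\in\mathcal O^{\mathrm{op}}}\mathrm{Hom}_{\mathcal T_x}(\Ww'',\Ww')
\]
is, by Remark~\ref{rem:stalk}, the space of isomorphisms between the germs of $\Ww$ and $\Ww'$ which respect their identifications with $x$. This space is contractible. By Quillen's Theorem~A we get $|\mathcal T_x|\simeq|\mathcal O|\simeq\mathrm{pt}$.
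\end{proof}

The following step adapts the argument of \cite[\S2.2]{CCL24}. Germs of embeddings at the origin take the place of the isotropy functors used there.

\begin{proposition}\label{prop:kan}
The functor $\Ww\mapsto\Gamma_c(|\Ww|)$ on $\Emb_d$ is left Kan extended from $\Eucl_d$.
\end{proposition}
\begin{proof}
Let $\mathcal B$ be the poset of Euclidean open substacks of $\Ww$. By Proposition~\ref{prop:local}(1), the elements of $\mathcal B$ containing a given point form a cofiltered poset, which has contractible nerve. We deduce two facts from this.

First, the colimit of $\mathcal B$ in $\Shv(|\Ww|)$ has contractible stalks, so it is terminal by hypercompleteness. As $\Gamma_c$ is a cosheaf, we get
\[
\colim_{\Uu\in\mathcal B}\Gamma_c(|\Uu|)\simeq\Gamma_c(|\Ww|).
\]

Second, for every $V\quot H$ in $\Eucl_d$, the map
\[
\colim_{\Uu\in\mathcal B}\Emb(V\quot H,\Uu)\to\Emb(V\quot H,\Ww)
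\]
is a weak equivalence. To see this, let $V_r\subseteq V$ be the invariant open ball of radius $r$, and put $\Emb_0(-)=\colim_{r\to0}\Emb(V_r\quot H,-)$. The inclusions $V_r\quot H\to V\quot H$ are isotopy equivalences, so we may replace $\Emb(V\quot H,-)$ by $\Emb_0$. A point $e$ of the stalk of $\Emb_0(\Ww)$ at $(S,s)$ lies in the subsheaf $\Emb_0(\Uu)$ exactly when $e(s,0)\in|\Uu|$. The map thus has contractible fibers on stalks.

Let $L$ be the left Kan extension of $\Gamma_c$ from $\Eucl_d$. The second fact gives $L(\Ww)\simeq\colim_{\mathcal B}L(\Uu)$. Since $L(\Uu)\simeq\Gamma_c(|\Uu|)$ for Euclidean $\Uu$, the first fact finishes the proof.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
For every flexible structure $\theta$ on $d$-dimensional stacks, there is an equivalence $B\Cob_d^\theta\simeq\Omega^{\infty-1}\MT\theta$.
\end{theorem}
\begin{proof}
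Passing from a prespectrum to its associated spectrum preserves colimits. By Proposition~\ref{prop:bar} and Lemma~\ref{lem:zero}, the spectrum associated with $\Piinfty\Psi_\bullet$ is therefore $\colim_{\Emb_d^\theta}\Gamma_c$. The projection $\Emb_d^\theta\to\Emb_d$ is a right fibration, so it induces equivalences on slices. Hence Proposition~\ref{prop:kan} identifies this colimit with $\colim_{\Eucl_d^\theta}\Gamma_c=\MT\theta$. By Propositions~\ref{prop:walls} and \ref{prop:omega}, we conclude that
\[
B\Cob_d^\theta\simeq\Piinfty\Psi_1\simeq\Omega^{\infty-1}\MT\theta.\qedhere
\]
\end{proof}

\section{Isotropy and group actions}\label{sec:cons}
We now decompose $\MT\theta$ into Thom spectra, and spell out the theorem for the structures of Proposition~\ref{prop:examples}.

\subsection{Isotropy separation}

\begin{lemma}\label{lem:EI}
If two Euclidean stacks embed into each other, then they are isomorphic, and every open embedding between them is an equivalence in $\Eucl_d$.
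\end{lemma}
\begin{proof}
Let $e\colon V\quot H\to V'\quot H'$ be an open embedding. It identifies $H$ with the stabilizer of a vector $v'\in V'$. There is also an injection $H'\to H$, so this stabilizer has the same dimension and number of components as $H'$. Thus $v'$ is fixed, and after a translation we may assume $v'=0$. The two origins then have the same type. The image of $e$ contains a ball around the origin, whose preimage contains a ball around the origin. Inclusions of balls are isotopy equivalences, so $e$ is an equivalence by two-out-of-six.
\end{proof}

\begin{proposition}\label{prop:separation}
Let $\Ff\subset\Ff'$ be open sets of types which differ by a single type $V\quot H$. The objects of $\Eucl_d^\theta$ of this type span an $\infty$-groupoid $B$, and there is a cofiber sequence
\[
\MT\theta_\Ff\to\MT\theta_{\Ff'}\to\colim_B\bbD(S^{V^H}).
\]
The last term is the Thom spectrum of a spherical fibration of dimension $-\dim V^H$ over $B$.
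\end{proposition}
\begin{proof}
The first claim follows from Lemma~\ref{lem:EI}. For a Euclidean stack $\Uu$ with type in $\Ff'$, let $\Uu_\Ff\subseteq\Uu$ be the open substack of points with type in $\Ff$. We take the colimit over all such $\Uu$ in $\Eucl_d^\theta$ of the sequences \eqref{eq:loc} for $|\Uu_\Ff|\subseteq|\Uu|$.

A Euclidean stack with type in $\Ff$ embeds in $\Uu$ only through $\Uu_\Ff$. By Proposition~\ref{prop:kan}, the first term $\Gamma_c(|\Uu_\Ff|)$ is therefore left Kan extended from the objects with type in $\Ff$, and its colimit is $\MT\theta_\Ff$. The third term vanishes on those objects, and equals $\Gamma_c(V^H)$ on $B$. As $\Ff$ is open, every morphism with source in $B$ has target in $B$. So the third term is left Kan extended from $B$.
\end{proof}

There are countably many types, and each Euclidean stack has only finitely many types of points. By Lemma~\ref{lem:EI}, we can thus enumerate the types so that every initial segment is open. This gives an exhaustive filtration of $\MT\theta$ with the above Thom spectra as layers.

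\subsection{Lie group actions}
Let $G$ be a Lie group and $\Theta$ a $(G\times GL_m)$-space. For the structure of Proposition~\ref{prop:examples}(3), we obtain the cobordism category $\Cob_m^{G,\Theta}$ of proper $G$-manifolds with compact orbit space and tangential $\Theta$-structure. Let $\Disk_m^{G,\Theta}$ be the $\infty$-category of $m$-dimensional $G$-manifolds $G\times_HV$ with $H$ compact, equipped with $\Theta$-structures, and of equivariant open embeddings.

\begin{corollary}\label{cor:G}
There is an equivalence
\[
B\Cob_m^{G,\Theta}\simeq\Omega^{\infty-1}\colim_{G\times_HV\,\in\,\Disk_m^{G,\Theta}}\bbD(S^V/H).
\]
In particular, for compact $G$ and $\Theta=\mathrm{pt}$ we have $\mathcal N_{m-1}^G\cong\pi_{-1}\MT_m^G$.
\end{corollary}
\begin{proof}
Here $\Psi_n$ is the sheaf of germs of families of proper $G$-manifolds with $\Theta$-structure. We may therefore form the bar construction of Proposition~\ref{prop:bar} with proper $G$-manifolds and equivariant embeddings in place of stacks and their embeddings. The proofs of Propositions~\ref{prop:bar} and \ref{prop:kan} use only the two parts of Proposition~\ref{prop:local}. For $G$-manifolds, part (1) holds with the tubes $G\times_HV$ as a basis, by the slice theorem \cite{Pal61}. Part (2) follows by parallel transport for an invariant connection. The proof of Theorem~\ref{thm:main} then gives the stated formula. The last claim is the effect on components.
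\end{proof}

\begin{corollary}\label{cor:layers}
For compact $G$, the spectrum $\MT_m^G$ has an exhaustive filtration with one layer $MTO(\dim V^H)\wedge BW_+$ for each isomorphism class of $G\times_HV$ in $\Disk_m^G$. Here $W$ is the Weyl group of the diagonally embedded subgroup $H\subseteq G\times O(V/V^H)$.
\end{corollary}
\begin{proof}
The argument of Proposition~\ref{prop:separation} applies to $\Disk_m^G$, so we need only determine the self-embeddings of $G\times_HV$. By the uniqueness of equivariant tubular neighborhoods \cite[Chapter~VI]{Bre72}, these are equivalent to the group of orthogonal $G$-vector bundle automorphisms of $G\times_HV\to G/H$. This group is the Weyl group of $H$ in $G\times O(V)$. It splits as $O(V^H)\times W$, and only the first factor acts on the closed stratum $V^H$ of the orbit space.
\end{proof}

\begin{example}
Consider oriented surfaces with a circle action which is effective on every component. There are three local models: the free tube $\bbT\times\R$, and the standard representation $\mathbb C$ with either orientation. Each has automorphism group equivalent to $\bbT$, and the embeddings of the tube into either plane form a space equivalent to $\bbT$. The indexing category is thus $B\bbT\times(\bullet\leftarrow\bullet\rightarrow\bullet)$. The orbit space of the tube is a line and contributes $\bbS^{-1}$. The orbit space of a plane is a closed half-line and contributes $0$. The colimit is $\Sigma^\infty_+B\bbT$, so the classifying space of this cobordism category is $\Omega^{\infty-1}\Sigma^\infty_+\mathbb{CP}^\infty$.
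\end{example}

\subsection{Orbifolds and global spaces}
By Proposition~\ref{prop:examples}(4), Theorem~\ref{thm:main} applies to orbifolds with tangential structure. By Proposition~\ref{prop:examples}(2), we may also restrict to effective orbifolds. In the oriented case the answer has a simple rational form.

\begin{corollary}
Let $\theta$ be the structure of an oriented orbifold, or of an effective oriented orbifold. For all $k\geq0$ there is an isomorphism
\[
\pi_k(B\Cob_d^\theta)\otimes\Q\cong H_{k+d-1}(|\Eucl_d^\theta|;\Q).
\]
\end{corollary}
\begin{proof}
If a finite group $H$ preserves an orientation of $V$, then $H_c^*(V/H;\Q)$ is one-dimensional and concentrated in degree $d$. The orientation of the principal stratum singles out a generator, which oriented open embeddings preserve. So the diagram $\Q\otimes\bbD(S^V/H)$ is constant with value $\Sigma^{-d}\Q$.
\end{proof}

Finally, we let the background vary. Recall from \cite{CCL24} the global indexing category $\Glo$ and the global homotopy type functor $\Piinfty^{\Glo}\colon\Shv(\SepStk)\to\mathrm{PSh}(\Glo)$. The cobordism theory of stacks is a homology theory on global spaces:

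\begin{corollary}
There is a colimit-preserving functor $\mathbf M_d$ from $\mathrm{PSh}(\Glo)$ to spectra such that, for every $\Xx\in\Shv(\SepStk)$, the cobordism category of $d$-dimensional stacks with a map to $\Xx$ has classifying space $\Omega^{\infty-1}\mathbf M_d(\Piinfty^{\Glo}\Xx)$.
\end{corollary}
\begin{proof}
The spectrum $\MT\theta$ depends only on the restriction of $\Piinfty\theta$ to $\Eucl_d$, and as a functor of this presheaf it preserves colimits. By \cite[Proposition~2.15 and Lemma~2.25]{CCL24}, the space $\Piinfty\theta_\Xx(V\quot H)$ is the value at $V\quot H$ of the homotopy localization of $\Xx$. Hence $\Xx\mapsto\MT\theta_\Xx$ factors through this localization, which is $\mathrm{PSh}(\Glo)$ by \cite[Theorem~2.32]{CCL24}. There, evaluation at $V\quot H$ agrees with evaluation at the classifying stack of $H$, and so preserves colimits.
\end{proof}

\end{document}
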